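\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{itheo}{Theorem}
\renewcommand{\theitheo}{\Alph{itheo}}
\newtheorem{iconj}[itheo]{Conjecture}
\newtheorem{icoro}[itheo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\on}{\operatorname}
\newcommand{\Fil}{\on{Fil}}
\newcommand{\gr}{\on{gr}}
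\newcommand{\DR}{\on{DR}}
\newcommand{\inc}{\on{inc}}
\newcommand{\pr}{\on{pr}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\win}{W^{\mathrm{in}}}
\newcommand{\wout}{W^{\mathrm{out}}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ddR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\dst}{\mathbf{D}_{\mathrm{st}}}
\newcommand{\dpst}{\mathbf{D}_{\mathrm{pst}}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}

\title{Deformations of geometric $p$-adic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $p$-adic representations of a $p$-adic field which are subquotients of the \'etale cohomology of smooth projective varieties. We prove that this property is an open condition on the Hodge filtration: every small deformation of the filtration of such a representation again comes from geometry, including the deformations which violate Griffiths transversality. There is no hypothesis on $p$, on the field, on the weights or on the variety. The main ingredient is a degenerating family with arbitrarily many parameters, in which the existence of the required subquotient is expressed by a fixed number of equations.
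\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$, with absolute Galois group $G_K$. Call a $p$-adic representation of $G_K$ \emph{geometric} if it is a subquotient of a finite direct sum of representations $H^i(X_{\overline K},\Qp)(j)$, with $X$ smooth and projective over $K$. Such a representation is de Rham, and the eigenvalues of Frobenius on its Weil--Deligne representation are Weil numbers (see the discussion in \cite{Be2}). Frobenius is also expected to be semisimple. The question behind this paper is the converse, a local analogue of the Fontaine--Mazur conjecture \cite{FM}:

\begin{iconj}\label{conj}
A de Rham representation of $G_K$ whose Frobenius is semisimple, with Weil numbers as eigenvalues, is geometric.
\end{iconj}

For characters, this follows from complex multiplication. For weights $0$ and $1$ one can use the theories of Honda--Tate and Serre--Tate, as Volkov does over $\Qp$ in \cite{Vo}. In general, the conjecture asserts that geometry imposes no condition on the Hodge filtration beyond admissibility. The corresponding assertion over $\mathbf C$ is false. By Griffiths transversality, the Hodge structures of geometric origin have measure zero in any period domain whose horizontal distribution is a proper subbundle (see \cite{Kr} for a refinement). Griffiths transversality holds over $K$ too. We nevertheless prove:

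\begin{itheo}\label{main}
Let $V$ be a geometric representation of $G_K$. Every filtration on $\ddR(V)$ which is close enough to the Hodge filtration makes $\dpst(V)$ admissible, and the resulting representation is geometric.
\end{itheo}

The geometric locus is therefore open in every period domain. If it is not empty, it is Zariski dense and has positive measure. No hypothesis is made on the reduction of the varieties, and Frobenius is not assumed to be semisimple.

Fontaine's conjecture on limits \cite{Fo}, proved by Berger \cite{Be} for unramified $K$ and by Liu \cite{Li} in general, says that being crystalline passes from a sequence with bounded weights to its limit. Being geometric passes in the other direction:

\begin{icoro}\label{corlim}
Let $T$ be a lattice in a geometric crystalline representation $V$. Let $T_i$ be lattices in crystalline representations $V_i$ with bounded weights, such that $T_i/p^i\simeq T/p^i$, and $\dcris(V_i)\simeq\dcris(V)$ as $\phi$-modules. Then $V_i$ is geometric for $i\gg0$.
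\end{icoro}

After an unramified extension, we also obtain Conjecture \ref{conj} on a nonempty open set for every Frobenius and all weights allowed by Mazur's inequality. Here a representation with coefficients is called geometric if the underlying $\Qp$-representation is.

\begin{icoro}\label{corweil}
Let $q$ be the order of the residue field of $K$. Let $\alpha_1,\dots,\alpha_d\in\Qpb$ be $q$-Weil numbers whose slopes $v_p(\alpha_i)/v_p(q)$ lie in the convex hull of the permutations of $(h_1,\dots,h_d)\in\mathbf Z^d$. Over a suitable unramified extension of $K$, of degree $f$, and with large enough coefficients, consider the semisimple $\phi$-module with eigenvalues $\alpha_i^f$. Among its filtrations with jumps $h_1,\dots,h_d$ at every embedding, those which define geometric representations form a nonempty open set.
\end{icoro}

The proof of Theorem \ref{main} has two steps. The first is geometric. We place $V$ in the limit cohomology of a pencil of hypersurfaces which also has a totally degenerate fibre. We then take the fibre product with a family of elliptic curves. This family is made of Tate curves outside $r$ small discs, all close to the totally degenerate fibre. The resulting cohomology $W$ contains $\dpst(V)$ as a subquotient, with the wrong filtration. Each disc contributes one parameter, and adds to $W$ only classes on which $\phi$ is a power of $p$.

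The second step is linear algebra. We construct a sub-$(\phi,N)$-module of $W$ which depends on the parameters. It is this dependence which gets around Griffiths transversality. Since the new classes are ordinary, the obstruction to realizing a given filtration on $V$ lies in a vector space which does not depend on $r$. A monodromy argument shows that the contributions of the discs span this space, and the implicit function theorem concludes.

The reduction to degenerating hypersurfaces is in the spirit of Scholl \cite{Sc}. The use of monodromy to make $p$-adic periods generic is familiar from \cite{LV}. Adding auxiliary points until they kill a fixed obstruction group is the principle of Ramakrishna's method \cite{Ra}.

\begin{rema}
We do not prove Conjecture \ref{conj}. By Theorem \ref{main}, what is missing is that the geometric locus is dense and closed. Our proof gives no uniform lower bound for the size of the neighbourhood.
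\end{rema}

\section{Reminders and notation}

\subsection{Filtered modules}
Filtrations are indexed so that $H^i_{\mathrm{dR}}$ has jumps in $[0,i]$. We set $\log p=0$, and $K_0$ is the maximal unramified subfield of $K$. Recall that if $V$ is de Rham, a sub-$(\phi,N)$-module of $\dst(V)$ with $t_H=t_N$ is $\dst$ of a subrepresentation.

A filtration on a graded module $X=\bigoplus X_j$ is \emph{opposite} to the grading if $X=\Fil^j\oplus X_{<j}$ for all $j$. We then write $\pi_j$ for the projection onto $X_{<j}$. The map $1-\pi_j$ identifies $X_j$ with $\gr^jX$. A $(\phi,N)$-module is \emph{of Tate type} if it has the form $K_0\otimes_{\Qp}\bigoplus M_i$ with $\phi=p^i$ on $M_i$. A filtration on it is \emph{ordinary} if it is opposite to this grading.

\begin{lemm}\label{reduc}
If Theorem \ref{main} holds for $V$, it holds for the Tate twists and the subquotients of $V$. If it holds for the restriction of $V$ to a finite extension of $K$, it holds for $V$.
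\end{lemm}

\begin{proof}
Let $V_2\subset V_1\subset V$, and split the corresponding flag of filtered $K$-vector spaces. A small deformation of the filtration of $V_1/V_2$ then extends to one of $V$. The members of the flag keep their $t_H$ and $t_N$, so they remain subobjects. Next, admissibility can be checked after a finite extension. Finally, a representation embeds in the induction of its restriction, and induction preserves geometric representations.
\end{proof}

We may therefore enlarge $K$ finitely many times.

\subsection{The Hyodo--Kato structure}
We use the following theorem of Colmez and Nizio\l{} \cite{CN}. See also \cite{BGV,Sh} for the comparison with algebraic varieties.

\begin{theo}\label{hk}
If $X$ is a smooth partially proper rigid variety over $K$, then $H^i_{\mathrm{dR}}(X)$ underlies a pro-object of the category of $(\phi,N,G_K)$-modules. Pullbacks, cup products and Mayer--Vietoris boundary maps are morphisms. If $X$ is algebraic, this object is $\dpst(H^i(X_{\overline K},\Qp))$.
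\end{theo}

It implies a logarithmic variant of the local constancy of \cite{Shi}.

\begin{lemm}\label{loglem}
Let $\cB$ be an open polydisc with coordinates $(s,c)$, and let $\mathcal X$ be a smooth projective family over $\cB^*=\{s\neq0\}$. Let $H$ be a horizontal subbundle of its de Rham cohomology, whose fibre at each $K$-point is a semistable subobject. Suppose that $H$ is extended to $\cB$, with a logarithmic pole and a nilpotent residue along $s=0$.

After shrinking $\cB$, there are a $\phi$-module $M$, operators $N_0,N_1$ on $M$ and an isomorphism $H\simeq\OO_{\cB}\otimes_{K_0}M$ with the following property: the fibre of $H$ at any $K$-point with $s=p^\nu$ is the $(\phi,N)$-module $(M,N_0+\nu N_1)$. In this frame the connection is $d+(\text{constant})\,ds/s$.
\end{lemm}

\begin{proof}
After shrinking, $H$ has a frame in which $\nabla=d+\mathfrak r\,ds/s$, with $\mathfrak r$ constant and $\mathfrak r^{k+1}=0$. Let $\mathcal T$ be the Tate curve of parameter $s$. Its $H^1$ has a basis $\gamma_0,\gamma_1$ with $\nabla\gamma_0=0$ and $\nabla\gamma_1=\gamma_0\,ds/s$. At $s=p^\nu$ we have $\phi=\on{Diag}(1,p)$ and $N\gamma_1=\pm\nu\gamma_0$.

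The Leray spectral sequence of $\mathcal X\times_{\cB^*}\mathcal T^k\to\cB^*$ degenerates, by hard Lefschetz. So the space of horizontal sections of the relative cohomology is a quotient of the cohomology of the total space. By Theorem \ref{hk}, it has a structure for which evaluation at every $K$-point is an injective morphism. The horizontal sections of $H\otimes\on{Sym}^kH^1(\mathcal T)$ form a subobject $M$. They are the sections
\[ \textstyle\sum_j\frac{(-1)^j}{j!}\,\mathfrak r^jh\otimes\gamma_0^{k-j}\gamma_1^j, \]
with $h$ constant in our frame. Taking the coefficient of $\gamma_0^k$ gives the lemma.
\end{proof}

\subsection{The complex $\DR$}
Let $\mathcal V$ be a filtered connection on an open subset of $\PP^1$, underlying a direct summand of a polarized variation of Hodge structures. Extend it to $\PP^1$ so that the eigenvalues of the residues lie in $[0,1)$, and put
\[ \DR(\mathcal V)=\big[\,\mathcal V\to\{\omega\in\mathcal V\otimes\Omega^1(\log):\ \on{Res}\omega\in\on{im}\on{Res}\nabla\}\,\big]. \]
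The subcomplex $\Fil^j$ is induced by $\Fil^j\mathcal V$ in degree $0$ and by $\Fil^{j-1}\mathcal V$ in degree $1$. By Zucker \cite{Zu}, this complex computes $H^*(\PP^1,j_*\mathcal V)$ with its Hodge filtration, and its spectral sequence degenerates at $E_1$. In particular, if $H^0$ and $H^2$ vanish, they also vanish for the graded complex.

At a unipotent point the residue is strict for the filtration. There the subcomplex formed by the sections killed by the residue, and by the forms without pole, is filtered quasi-isomorphic to $\DR(\mathcal V)$. Poincar\'e duality is obtained by pairing this subcomplex with $\DR(\mathcal V^*)$.

\section{A good pencil of hypersurfaces}

\subsection{Transcendental cohomology}
Let $X$ be smooth and projective of pure dimension $n$. Let $H^n_{\mathrm{div}}\subset H^n(X)$ be the subspace of classes supported on a divisor, and let $H^n_\tr(X)$ be its orthogonal. The Hodge--Riemann relations give $H^n=H^n_{\mathrm{div}}\oplus H^n_\tr$, and $H^n_\tr$ is a birational invariant.

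\begin{lemm}\label{trans}
Up to a finite extension and a Tate twist, every geometric representation is a subquotient of some $H^n_\tr(X)$, with $n\geq3$ odd and $X$ possibly disconnected.
\end{lemm}

\begin{proof}
The space $H^n_{\mathrm{div}}$ is a quotient of a twist of the cohomology of a variety of smaller dimension. By the Lefschetz theorems and induction, a geometric representation is a subquotient of a sum $\bigoplus_aH^{n_a}_\tr(X_a)(j_a)$.

Let $\mathcal T$ be a Tate curve whose $j$-invariant is transcendental over a finitely generated field of definition of $X$. We claim that
\[ H^n_\tr(X)\otimes H^1(\mathcal T)\subset H^{n+1}_\tr(X\times\mathcal T). \]
We may work over $\mathbf C$, with $\mathcal T$ very general. The space $H^{n+1}_{\mathrm{div}}$ is stable under $-1\in\on{Aut}\mathcal T$. By monodromy, its $(-1)$-eigenspace has the form $H'\otimes H^1(\mathcal T)$. It is supported on a divisor $Z$. Let $\mathcal T$ degenerate to a nodal curve, and let $Z_0\subset X\times\Gm$ be the limit of $Z$. Choose a dense affine open $X^\circ$ over which $Z_0$ is finite, and a compact deformation retract $X^c$ of $X^\circ$. If $\gamma$ is a large circle in $\Gm$, then $X^c\times\gamma$ misses $Z_0$. It therefore misses $Z$ in the nearby fibres, where $\gamma$ is not homologous to zero. So $H'$ vanishes on $X^\circ$, that is $H'\subset H^n_{\mathrm{div}}$. This proves the claim.

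Now $H^1(\mathcal T)$ has subquotients $\Qp$ and $\Qp(-1)$. We take $n$ large and odd, and let $X$ be the disjoint union of the products of each $X_a$ with $n-n_a$ independent Tate curves.
\end{proof}

\subsection{The connection $\cL_0$}
We write $w$ for the coordinate on $\PP^1$. We write $\theta$ for the map induced by $\nabla_{\partial/\partial w}$ on the graded pieces of a filtered connection.

\begin{prop}\label{pencil}
Let $X$ and $n$ be as above. After enlarging $K$, there is a smooth family of hypersurfaces of $\PP^{n+1}$, over an open subset of $\PP^1$ containing $0$, whose cohomology $\cL_0$ in degree $n$ has the following properties.
\begin{enumerate}
\item Its monodromy is Zariski dense in the symplectic group.
\item Its monodromy at $\infty$ is unipotent, with logarithm $N_\infty$, and $H^n_\tr(X)$ embeds in the representation $S=\ker N_\infty/(\ker N_\infty\cap\on{im}N_\infty)$.
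\item Its fibre at $0$ is semistable, of Tate type $K_0\otimes D$ with $D=\bigoplus_{i=0}^nD_i$, and ordinary. The map $N^n:D_n\to D_0$ is bijective and $\dim D_n\geq2$.
\item At $0$, all the maps $\theta^k:\gr^i\cL_0\to\gr^{i-k}\cL_0$ have maximal rank.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a reduced hypersurface $F_0=0$ of degree $d\geq n+3$ whose components include birational models of all the components of $X$. We take the family $F_1+(w+w^e)F_0=0$, with $e$ sufficiently divisible and $F_1=\sum\eps_ap^{h(a)}x^a$. Here $h$ induces a unimodular triangulation of the simplex of exponents, and the $\eps_a$ are general units. Such forms $F_1$ are Zariski dense.

(1) The universal family has Zariski dense monodromy \cite[\S5]{De}. Projection from the point $F_0$ is a fibration on a dense open subset of its base. So the monodromy of a general line through $F_0$ is a normal subgroup. It is infinite by (4), hence Zariski dense, and this persists on a finite cover.

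(2) The family has a semistable model at $\infty$. Let $Z^{(0)}$ be the disjoint union of the components of the special fibre, and $Z^{(1)}$ that of their double intersections. The weight spectral sequence \cite{Ste} identifies $S$ with the kernel of $H^n(Z^{(0)})\to H^n(Z^{(1)})$ modulo classes supported on $Z^{(1)}$. The space $H^n_\tr(Z^{(0)})$ lies in this kernel and meets $H^n_{\mathrm{div}}$ trivially. It contains $H^n_\tr(X)$.

(3) The initial degenerations of $F_1=0$ are products of tori and of complements of hyperplane arrangements. By \cite[\S3]{HK}, after enlarging $K$, a toric modification of $F_1=0$ has a strictly semistable model whose closed strata are stratified by such varieties. These closed strata have integral Chow motives of Tate type. They are therefore ordinary, and their cohomology is spanned by algebraic cycles. Hence $\dst$ is of Tate type by \cite{Mo}, and ordinary by \cite{Il}. The assertion on $N^n$ is the weight-monodromy theorem for hypersurfaces \cite{BKV}. Finally $\dim D_n=h^{n,0}\geq2$.

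(4) The map $\theta$ is multiplication by $F_0$ in the Jacobian ring of $F_1$. Maximal rank is an open and $\on{GL}_{n+2}$-invariant condition on the pair $(F_0,F_1)$. By \cite{St}, it holds if $F_1$ is the Fermat form and $F_0=(\sum x_i)^d$. This last form lies in the orbit closure of every nonzero form. So the condition holds for our $F_0$ and a general $F_1$.
\end{proof}

By (4), $\theta^2$ is injective on $\gr^n$, and $\theta^3$ is nonzero on $\gr^i$ for $3\leq i\leq n$. By Lemmas \ref{reduc} and \ref{trans}, \emph{it is enough to prove Theorem \ref{main} for $S$.}

\subsection{The spaces $J$, $C$ and $P$}\label{jcp}
Let $m=p^3-1$, so that $-1$ is not a power of $p$ modulo $m$. Put $E=\Qp(\mu_m)$ and $R=K\otimes_{\Qp}E$, and assume that $\mu_{3m}\subset K$. Let $\chi$ be the rank one $E$-local system attached to the cover $v^m=w/(w-1)$ and to a faithful character of $\mu_m$. Put $\cL=\cL_0\otimes\chi$ and $\cL'=\cL_0\otimes\chi^{-1}$. \emph{A prime always denotes the object obtained by replacing $\cL$ by $\cL'$.} All cohomology groups are now $R$-modules.

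Let $J=H^1(\DR(\cL))$. Let $\DR^+(\cL)$ be the larger complex in which the residue at $\infty$ is allowed to lie in $\ker N_\infty+\on{im}N_\infty$, and let $C=H^1(\DR^+(\cL))$. Thus $J\subset C$ are the steps of weights $n+1$ and $n+2$ in the weight filtration of $H^1(\mathbf A^1,j_*\cL)$. They come from Galois representations, which we assume to be semistable. Their jumps lie in $[0,n+1]$, and
\[ C/J=E\otimes\ddR(S(-1)). \]
The field $K$ is now fixed. Choose a splitting of the filtration of $\ddR(S)$ compatible with its pairing. Lift it to splittings $C=\bigoplus C_j$ and $C'=\bigoplus C'_j$, for which $J$ and $J'$ are graded.

Choose a small open disc $\Delta=\{|w|<\rho\}$ on which $\cL_0=\OO\otimes D$ as a connection, and on which the filtration stays ordinary. Fix $\rho_0<\rho$. Let $\Delta^\flat$ be the nonempty open set of $y\in K$ such that $0<|y|<\rho_0$ and $y/(y-1)$ is an $m$-th power. For $y\in\Delta^\flat$, the choice of a root identifies $\cL_y$ with $R\otimes D$.

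Let $y_1,\dots,y_r\in\Delta^\flat$ be distinct. Let $P$ be the $H^1$ of the subcomplex of $\DR^+(\cL)$ whose sections of degree $0$ vanish at the $y_i$. There is a strict exact sequence
\[ 0\to A\to P\to C\to0,\qquad A=\textstyle\bigoplus_i\cL_{y_i}. \]
Because of $\chi$, the connection $\cL$ has no cohomology on $\Delta$. Restriction to $\Delta$ therefore splits the sequence, and $P=C\oplus A$. This makes $P$ graded, and its filtration is opposite to the grading.

Let $P^\vee=C^\vee\oplus A^\vee$ be the dual of $P'=C'\oplus A'$, twisted by $(-n-2)$. Then $P^\vee_j$ is dual to $P'_{n+2-j}$, and the degrees of $C^\vee$ lie in $[1,n+2]$.

A class $\alpha\in\Fil^jP$ is represented near $y=y_i$ by a form $k\,dw$ with $k\in\Fil^{j-1}\cL$. The value $k(y)$ defines a map $\kappa_y:\gr^jP\to\gr^{j-1}\cL_y$. On $\cL_y\subset A$ this map is $\pm\theta$. We put
\[ \beta_y(\alpha,\alpha')=\langle\theta\kappa_y\alpha,\kappa_y\alpha'\rangle\qquad(\alpha\in\gr^jP,\ \alpha'\in\gr^{n+3-j}P'). \]
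We also view $\beta_y$ as a graded map $P_j\to P^\vee_{j-1}$.

\section{The family $W$}

Let $c_1,\dots,c_r\in K^\times$, and define a rational function $g$ by
\[ 1/g=\textstyle\sum_i c_i/(w-y_i). \]
We say that $(y,c)$ is \emph{good} if $\sum c_i\neq0$ and if the $r-1$ finite poles $z_k$ of $g$ are simple and lie in $\Delta^\flat$. Then $g$ has a simple pole at $\infty$. In this chapter $(y,c)$ is good. We let $\cB$ be a small polydisc with coordinates $(t,c)$, centred at $t=0$ and at the given $c$. We shrink it without comment.

\subsection{The Hesse pencil}
Let $\cU$ be the $H^1$ of the cubics $s(X^3+Y^3+Z^3)=3uXYZ$, and put $t=s^3$ and $\partial=\nabla_{\partial/\partial u}$. The Picard--Fuchs operator is $L_t=\partial(u^3-t)\partial+u$. Thus $\cU$ has a basis $f_0,f_1$, with $f_1$ spanning $\Fil^1$, such that
\[ \partial f_0=uf_1,\qquad\partial f_1=-f_0/(u^3-t). \]
The pairing $\langle f_0,f_1\rangle$ is a nonzero constant. Where $t/u^3$ is small, the cubic is a Tate curve, and $L_t$ has the solution
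\[ \varpi=u^{-1}\big(1+\tfrac29\,tu^{-3}+O(t^2)\big). \]
There we use the basis $e_0=\varpi f_0+(u^3-t)(\partial\varpi)f_1$ and $e_1=f_1/\varpi$. It satisfies
\[ \partial e_0=0,\qquad\partial e_1=-e_0/((u^3-t)\varpi^2). \]
After multiplying $f_0$ and $f_1$ by a constant, $e_0$ generates the topological $H^1$ of the Tate curve. It is then a Mayer--Vietoris boundary, so that $\phi e_0=e_0$ and $Ne_0=0$.

We pull back by $u=g(w)$. Choose small open discs $\Delta_i$ around the $y_i$, on which $u$ is a coordinate and $\chi$ is trivial. Let $Y^\circ$ be the complement in $\PP^1$ of slightly smaller closed discs. Define a filtered complex $\cK$ on $\PP^1\times\cB$ as follows. On $Y^\circ$ it is $\DR(\cL\otimes\cU)$, formed with the basis $e_0,e_1$. On $\Delta_i$ it is
\[ \cL f_0\oplus\cL f_1\longrightarrow\cL f_0\,\frac{du}{u^3-t}\oplus\cL f_1\,du. \]
For $t\neq0$ this is $\DR(\cL\otimes g^*\cU)$. Let $W=H^1(\cK)$.

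At a $K$-point with $t=p^{3\nu}$, the fibre of $W$ is $\ddR$ of a geometric representation. Indeed, consider the fibre product of the hypersurfaces, the cubics and the cover defining $\chi$. The $H^1$ of $\cL\otimes\cU$ is the direct summand of its $H^{n+2}$ cut out by $\mu_m$ and by the involution $-1$ of the cubics. The subspace $W$ comes from any smooth projective compactification.

On $\Delta_i$, the subcomplex $[\cL f_0\oplus(u^3-t)\cL f_1\to\cL f_0\,du\oplus\cL f_1\,du]$ is filtered quasi-isomorphic to $\cK$, and it pairs with $\cK'$ without poles. So the filtered Poincar\'e pairing between $W$ and $W'$ is defined on all of $\cB$.

\begin{lemm}\label{devis}
The sheaf $W$ is a vector bundle on $\cB$, filtered by subbundles, and its formation commutes with base change. At $t=0$ it is a successive strict extension of the following spaces, starting with the subobject:
\[ P,\qquad\textstyle\bigoplus_i\cL_{y_i}(-1)\oplus\bigoplus_k\cL_{z_k}(-1),\qquad J(-1),\qquad\bigoplus_i\cL_{y_i}(-2). \]
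\end{lemm}

\begin{proof}
At $t=0$ we have $e_0=f_0/u-uf_1$, $e_1=uf_1$ and $\nabla e_1=-e_0\,du/u$. On $\Delta_i$ the complex $\cK$ contains
\[ [\,u\cL e_0\oplus\cL e_1\to(\cL e_0\oplus\cL e_1)\,du/u\,]. \]
The quotient $[\cL_{y_i}f_1\to\cL_{y_i}f_0\,du/u^3]$ is filtered acyclic. We may therefore replace $\cK$ by this subcomplex, which we filter by the multiples of $e_0$.

These multiples form the complex defining $P$, with simple poles allowed at the $y_i$ and the $z_k$. To see this at $\infty$, note that $\ell e_0$ is in the image of the residue of $\cL\otimes\cU$ exactly when $\ell\in\ker N_\infty+\on{im}N_\infty$. The quotient is $\DR(\cL)(-1)$, with simple poles allowed at the $y_i$. Its filtration is the usual one because $N_\infty$ is strict.

This gives the four pieces. Their graded complexes have cohomology only in degree $1$. By semicontinuity the same holds for $\gr\cK$ on $\cB$, and the lemma follows.
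\end{proof}

\subsection{The inclusion $P\subset W$}
The inclusion $P\subset W$ at $t=0$ extends to a map $\inc:P\otimes\OO_\cB\to W$. Represent $\alpha\in P$ by a cocycle which is a single form on each $\Delta_i$, and let $F_i$ be the primitive of this form which vanishes at $y_i$. Then $\inc(\alpha)$ is the class of the cocycle equal to $\alpha\otimes e_0$ on $Y^\circ$ and to $0$ on $\Delta_i$, with transition $F_ie_0$ on $Y^\circ\cap\Delta_i$.

Pairing with $\inc(P')$ defines a map $\pr:W\to P^\vee$, which is filtered at $t=0$. Since $e_0$ is isotropic, $\langle\inc\alpha,\inc\alpha'\rangle$ only involves the residues at $\infty$. It is a nonzero constant times the pairing on $S$. In particular $\pr\circ\inc$ is a constant graded map $C\to C^\vee$ with kernel $J$, and it is zero on $A$.

The map $\inc$ does not respect the filtrations when $t\neq0$. We compute the defect to first order.

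\begin{prop}\label{first}
If $\alpha\in\Fil^jP$, then $\inc(\alpha)\equiv t\,d(\alpha)$ modulo $\Fil^jW$, for a section $d(\alpha)$ of $W/\Fil^jW$. There is a constant $\gamma\in K^\times$ such that at $t=0$, for all $\alpha'\in\Fil^{n+3-j}P'$,
\[ \langle d(\alpha),\inc\alpha'\rangle=\gamma\textstyle\sum_ic_i^3\,\beta_{y_i}(\alpha,\alpha'). \]
\end{prop}

\begin{proof}
Represent $\alpha$ by a cocycle in $\Fil^j$. Modulo $\Fil^j\cK$, only the transitions $F_ie_0$ remain. Fix $i$ and write $F=F_i$, so that $k=\partial F\in\Fil^{j-1}\cL$. For a section $a$ of $\cL$ put $\sigma(a)=af_0+(u^3-t)(\partial a)f_1$. Then
\[ \nabla\sigma(a)=(L_ta)f_1\,du,\qquad Fe_0\equiv\sigma(F\varpi)\mod\Fil^j. \]
Subtract the coboundary of $\sigma(F/u)$, which is regular on $\Delta_i$. We have
\[ L_t(F/u)=(u\partial)^2F-t\,\partial^2(F/u),\qquad(u\partial)^2F\in\Fil^{j-2}\cL. \]
So the new form on $\Delta_i$ is divisible by $t$ modulo $\Fil^j$. The new transition is $t\,\sigma(b)+O(t^2)$, where $b=\frac29Fu^{-4}$. This proves the first assertion.

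At $t=0$, the class $\inc\alpha'$ is represented in $\Fil^{n+3-j}\cK'$ by a cocycle which is the single form $k'e_0\,du$ near $\Delta_i$. The contribution of $y_i$ to the pairing is thus $\pm\on{Res}\langle\sigma(b),k'e_0\rangle\,du$. Up to a nonzero constant, this is
\[ \on{Res}\big\langle u\partial(Fu^{-3}),k'\big\rangle\,du=-2\langle k,\partial k'\rangle(y_i)-\tfrac12\langle\partial k,k'\rangle(y_i). \]
Since $k'\in\Fil^{n+2-j}\cL'$, the function $\langle k,k'\rangle$ vanishes identically. The residue is therefore $\frac32\langle\partial k,k'\rangle(y_i)$. As $dw/du=c_i$ at $y_i$, this equals $\frac32c_i^3\beta_{y_i}(\alpha,\alpha')$.
\end{proof}

\subsection{The action of $\phi$ and $N$ on $W$}
On the annulus $\rho_0<|w|<\rho$, the connection $\cL\otimes\cU$ is a successive extension of copies of $\chi$. It has no cohomology there. Hence
\[ W=\win\oplus\wout,\qquad\win=H^1(\Delta,\cK),\qquad\wout=H^1(\{|w|>\rho_0\},\cK). \]
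The map $\inc$ sends $A$ to $\win$ and $C$ to $\wout$. The map $\pr$ sends $\win$ to $A^\vee$ and $\wout$ to $C^\vee$. By Lemma \ref{devis}, $\pr$ induces an isomorphism $\wout/\inc(J)\simeq C^\vee\otimes\OO_\cB$. We can therefore grade $\wout$ so that $\inc$ and $\pr$ are graded, and we fix such a grading.

\begin{prop}\label{phin}
There are a graded $E$-vector space $M$, two operators $N_0,N_1$ of degree $-1$ on $M$, and an isomorphism $\win=\OO_\cB\otimes_{\Qp}M$, with the following properties.
\begin{enumerate}
\item At a $K$-point with $t=p^{3\nu}$, the space $K_0\otimes M$ is a sub-$(\phi,N)$-module of $W$ of Tate type, with $N=N_0+\nu N_1$. The map $\inc:C\to W$ is a morphism of $(\phi,N)$-modules.
\item The maps $\inc:A\to\win$ and $\pr:\win\to A^\vee$ are constant, graded and defined over $E$. They commute with $N$ for every $\nu$.
\item The filtration of $W$ is opposite to its grading.
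\end{enumerate}
\end{prop}

\begin{proof}
The class $\inc(\alpha)$, for $\alpha\in C$, restricts to $0$ over $\Delta$ and to the cup product $\alpha\cup e_0$ over $|w|>\rho_0$. The assertion on $C$ follows from Theorem \ref{hk}.

Let $H$ be the bundle $\win$ obtained when $\cL_0$ is replaced by the trivial connection. For $t\neq0$ it is a horizontal subobject of the $H^2$ of a smooth projective family of elliptic surfaces. Cup product gives $\win=D\otimes H$, compatibly with $\phi$ and $N$.

Let $\Delta^\circ$ be $\Delta\cap Y^\circ$ with $0$ and the $z_k$ removed. Taking residues around the $y_i$ and the $z_k$ identifies $H^1(\Delta^\circ,\chi)$ with $R(-1)^{2r-1}$. We have an exact sequence
\[ 0\to H^1(\Delta^\circ,\chi)\,e_0\to H^1(\Delta^\circ,\chi\otimes\cU)\to H^1(\Delta^\circ,\chi)\,e_1\to0. \]
Its maps are the cup product with $e_0$ and the pullback along the Tate uniformization. Let $H_{\leq1}\subset H$ be the kernel of the map to the right hand term, and let $H_0$ be the span of the classes $a_i=\inc(1_{y_i})$. Residues give maps
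\[ H/H_{\leq1}\to R(-2)^r,\qquad H_{\leq1}/H_0\to R(-1)^{2r-1}. \]
They are isomorphisms at $t=0$ by the proof of Lemma \ref{devis}, hence they are isomorphisms on $\cB$. Each $a_i$ is the Mayer--Vietoris boundary of $e_0$ on an annulus. It is therefore horizontal and fixed by $\phi$. So for $t\neq0$, the space $H$ is of Tate type, with slope filtration $H_0\subset H_{\leq1}\subset H$. The graded pieces of this filtration have horizontal frames on all of $\cB$.

Lift the vector field $3t\,\partial/\partial t$ by keeping $w$ fixed on $Y^\circ$, and as $3t\,\partial/\partial t+u\,\partial/\partial u$ on $\Delta_i$. Both lifts preserve $\cK$, the second one because $f_0$ and $f_1$ are homogeneous in $(s,u)$. The fields $\partial/\partial c_i$ lift likewise, keeping $u$ fixed on the discs. So the Gauss--Manin connection of $H$ has a logarithmic pole along $t=0$. Its residue is nilpotent, because of the horizontal frames above. Lemma \ref{loglem} now gives (1); the frame in that lemma depends only on $t=s^3$.

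The sections $a_i$ and the functionals $\langle\cdot,a_i'\rangle$ are horizontal, hence constant in this frame. They are compatible with $\phi$ and $N$. This gives (2).

It is enough to check (3) at $t=0$. The steps of the filtration of Lemma \ref{devis} are graded subspaces. On each of the four quotients the filtration is opposite to the grading, because the fibres of $\cL$ over $\Delta$ are ordinary.
\end{proof}

\section{Construction of a subobject of $W$}

\subsection{The obstruction $\Psi$}
Let $\eta$ be an endomorphism of $C$ which kills $J$ and strictly lowers the degree. Let $S_\eta$ be the $(\phi,N)$-module $C/J$ with the filtration $(1+\eta)\Fil$. Every small deformation of the filtration of $S$ gives such an $S_\eta$, with $\eta$ small.

We look for a subobject of $W$ of the form $\inc(C)\oplus R\otimes_E M^\circ$, with $M^\circ\subset M$ graded and stable under $N$. A vector $a$ of degree $j$ in this subobject should be corrected to the vector $a-\pi_ja$ of $\Fil^jW$. So we put the components of $\pi_ja$ into $M^\circ$, and we repeat. The process stops because the degree drops at each step. The following spaces index its steps.

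Let $R^*=\Hom_E(R,E)$. For $0\leq i\leq n+1$, define $E$-vector spaces $T_i$ and $R$-modules $G_i$ by $T_{n+1}=0$ and
\[ G_i=C_i\oplus(R\otimes_ET_i),\qquad T_i=NT_{i+1}\oplus\textstyle\bigoplus_{j>i}R^*\otimes_RG_j, \]
where $NT_{i+1}$ is a copy of $T_{i+1}$. Put
\[ \cI=\textstyle\bigoplus_j\Hom_R(G_j,C^\vee_{<j}). \]
\emph{This finite dimensional $\Qp$-vector space does not depend on $r$ or on $(y,c)$.}

Let $(t,c)\in\cB(K)$ with $t\in\Qp$, let $\nu\in\Zp$, and put $N=N_0+\nu N_1$. Define maps $v:G_j\to W$ and $\mu:T_i\to M_i$ by descending induction:
\begin{equation}\label{rec}
\begin{aligned}
&v=\inc\circ(1+\eta)\ \text{ on }C_j,&&v=1\otimes\mu\ \text{ on }R\otimes T_j,\\
&\mu(Na)=N\mu(a),&&\mu(\ell\otimes a)=(\ell\otimes1)\big((\pi_jva)_i\big)\quad(a\in G_j).
\end{aligned}
\end{equation}
Here $(\cdot)_i$ is the component in $R\otimes_EM_i$. Let $\Psi(t,c,\nu,\eta)\in\cI$ be the family of the $C^\vee$-components of the maps $\pr\circ\pi_j\circ v$. The function $\Psi$ is $\Qp$-analytic, and it is polynomial in $\nu$ and $\eta$.

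\begin{prop}\label{crit}
If $t=p^{3\nu}$ and $\Psi(t,c,\nu,\eta)=0$, then $S_\eta$ is admissible and geometric.
\end{prop}

\begin{proof}
Let $M^\circ=\bigoplus\mu(T_i)$. Put $\cN=\inc(C)\oplus R\otimes M^\circ$ and $\cN_0=\inc(J)\oplus R\otimes M^\circ$. These are graded subspaces of $W$. By Proposition \ref{phin} they come from sub-$(\phi,N)$-modules, and $t_N$ of each is the sum of its degrees.

The vanishing of $\Psi$ says that the component of $\pi_jv(G_j)$ in $\wout$ lies in $\inc(J)$. Its component in $\win$ lies in $R\otimes M^\circ$ by construction. So $\pi_jv(G_j)\subset\cN_0$. It follows that $(1-\pi_j)v(G_j)$ is contained in $\Fil^jW\cap\cN$, and that it maps onto $\cN_{\leq j}/\cN_{<j}$. Hence the filtration induced on $\cN$ is opposite to the grading, and
\[ \Fil^j\cN=\textstyle\sum_{k\geq j}(1-\pi_k)v(G_k). \]
In particular $t_H(\cN)=t_N(\cN)$. The same argument applies to $\cN_0$, since $\eta$ kills $J$. Both are therefore subobjects of $W$, and the formula for $\Fil^j\cN$ shows that $\cN/\cN_0=S_\eta$.
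\end{proof}

\subsection{The leading term of $\Psi$}
Running \eqref{rec} in $P$ instead of $W$, with $\eta=0$, gives maps $v^0:G_j\to P_j$. Let $\beta:P\to P^\vee$ be any graded map of degree $-1$. Define $v^1:G_j\to A^\vee_j$ and $\xi:G_j\to P^\vee_{<j}$ by
\begin{equation}\label{lin}
\begin{aligned}
&\xi=(1-\pi_{j-1})\,\beta\,v^0+\pi_j\,v^1,\\
&v^1=0\ \text{ on }C_j,\qquad v^1=1\otimes\mu^1\ \text{ on }R\otimes T_j,\\
&\mu^1(Na)=N\mu^1(a),\qquad\mu^1(\ell\otimes a)=(\ell\otimes1)\big((\xi a)_i\big),
\end{aligned}
\end{equation}
where $(\cdot)_i$ is now the component in $A^\vee_i$. Let $\psi(\beta)\in\cI$ be the $C^\vee$-component of $\xi$.

These formulas make sense for a single point $y\in\Delta^\flat$. In that case we put $\psi(y,\delta)=\psi(\delta\beta_y)$ for $\delta\in K$. This is $\Qp$-linear in $\delta$ and $\Qp$-analytic in $y$.

\begin{prop}\label{lead}
We have $\Psi(t,c,\nu,0)=t\sum_i\psi(y_i,\gamma c_i^3)+O(t^2)$.
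\end{prop}

\begin{proof}
Let $\beta=\gamma\sum c_i^3\beta_{y_i}$. For $a\in P_j$, write $a=(1-\pi_j)a+\pi_ja$. Proposition \ref{first} gives
\[ \pi_j\inc(a)=\inc(\pi_ja)+t\,d((1-\pi_j)a), \]
where $W/\Fil^j$ is identified with $W_{<j}$. It also gives $\pr d((1-\pi_j)a)=(1-\pi_{j-1})\beta a$ at $t=0$.

By descending induction, $v=\inc\circ v^0+t\,\dot v$ with $\dot v$ analytic. The map $\pr$ kills $\inc(\pi_jv^0)$, which takes values in $\inc(A)$. It commutes with $N$, and at $t=0$ it commutes with $\pi_j$. Apply $\pr$ to \eqref{rec}, divide by $t$ and set $t=0$. We obtain \eqref{lin}, with $v^1=\pr\dot v$.

Finally, $\beta_{y_i}$ factors through the quotient of $P$ and the subspace of $P^\vee$ attached to the single point $y_i$. Both are compatible with the $\pi_j$ and with $N$. So $\psi(\beta)$ is the stated sum.
\end{proof}

\subsection{The image of $\psi$}
The next statement is the heart of the proof.

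\begin{prop}\label{span}
The vectors $\psi(y,\delta)$, for $y\in\Delta^\flat$ and $\delta\in K$, span $\cI$ over $\Qp$.
\end{prop}

We extend scalars from $\Qp$ to $\Qpb$. Every $R$-module becomes a sum indexed by the pairs of embeddings $\iota:E\to\Qpb$ and $\tau:K\to\Qpb$, and $\cI$ becomes $\bigoplus_\iota\cI_\iota$. Let $\lambda=\sum\lambda_\iota$ be a linear form which kills all the $\psi(y,\delta)$. We must show that $\lambda=0$.

We have $\psi(y,\delta)=\sum_\tau\tau(\delta)\psi_\tau(y)$, where $\psi_\tau(y)$ is obtained by keeping only the $\tau$-component of $\beta_y$. So $\lambda$ kills each $\psi_\tau(y)$. By \eqref{lin}, $\psi_\tau(y)$ is a polynomial function of the following \emph{data}: for all $(\iota,\sigma)$, filtrations on $C_{\iota,\sigma}\oplus D$ and $C'_{\iota,\sigma}\oplus D$ which are opposite to the gradings; and for $\sigma=\tau$, the forms $\beta$. For each embedding $\sigma$ of $K$, the group
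\[ \Gamma_\sigma=\Big(\textstyle\bigoplus_\iota\Hom(C_{\iota,\sigma},D)\oplus\Hom(C'_{\iota,\sigma},D)\Big)\rtimes\on{Sp}(D) \]
acts on the data at $\sigma$.

\begin{lemm}\label{generic}
The equation $\lambda(\psi_\tau)=0$ still holds if the data at $y$ are translated by any element of $\prod_\sigma\Gamma_\sigma$ which keeps the filtrations opposite to the gradings.
\end{lemm}

\begin{proof}
As $y$ varies, $P$ is an algebraic connection with regular singularities. It is the extension of the constant connection $C$ by $\cL$ whose class is the inclusion of $C$ in $H^1(\cL)$. Its filtration and the form $\beta_y$ are algebraic in $y$. The identification $P=C\oplus(R\otimes D)$ is a horizontal frame near each point of $\Delta^\flat$.

Fix $\sigma$, and consider the algebraic monodromy group of $\bigoplus_\iota(P_{\iota,\sigma}\oplus P'_{\iota,\sigma})$. Its reductive quotient contains $\on{Sp}(D)$. The connections $\cL_{\iota,\sigma}$ and $\cL'_{\iota,\sigma}$ are irreducible. They are pairwise non-isomorphic, since by the choice of $m$ their monodromies at $0$ are distinct scalars. So if the unipotent radical were smaller than that of $\Gamma_\sigma$, it would kill a nonzero class in one of the $C_{\iota,\sigma}$ or $C'_{\iota,\sigma}$. That class would come from the $H^1$ of a reductive group, and would be zero. Hence the monodromy group contains $\Gamma_\sigma$.

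The Zariski closure of a horizontal frame is therefore stable under $\Gamma_\sigma$. Moreover, an analytic identity between the $\sigma(y)$ which holds for all $y$ in a disc of $K$ also holds for independent variables $y_\sigma$. The lemma follows.
\end{proof}

We now specialize the data. The form $\langle\cdot,N^n\cdot\rangle$ on $D_n$ is symmetric and nondegenerate. Choose a hyperbolic pair $\ell_n,\ell'_n$ for it, and put $\ell_i=N^{n-i}\ell_n$ and $\ell'_i=N^{n-i}\ell'_n$. The spans $\Lambda$ of the $\ell_i$ and $\Lambda'$ of the $\ell'_i$ are isotropic and dual to each other. The decomposition $D=\Lambda\oplus\Lambda'\oplus(\Lambda+\Lambda')^\perp$ is graded and stable under $N$, and $\on{GL}(\Lambda)\subset\on{Sp}(D)$. Let $\Lambda^\vee\subset A^\vee$ be the summand dual to $\Lambda'$.

Elements of $\Gamma_\sigma$ of the form $1+(\text{terms of negative degree})$ do not change $\beta$. By Lemma \ref{generic} we may thus make the following two choices independently.
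\begin{itemize}
\item The filtrations may be given by
\[ (1-\pi_j)\alpha=\alpha+x\alpha,\qquad(1-\pi_j)a=\mathfrak ua,\qquad(1-\pi_j)a^\vee=\mathfrak ua^\vee+x^\vee a^\vee \]
for $\alpha\in C_j$, $a\in A_j$ and $a^\vee\in A^\vee_j$. Here $\mathfrak u=\mathfrak u_\sigma$ is an arbitrary lower unitriangular element of $\on{GL}(\Lambda)$. The maps $x=x_{\iota,\sigma}:C\to\Lambda$ and $x^\vee=x^\vee_{\iota,\sigma}:\Lambda^\vee\to C^\vee$ are arbitrary maps which strictly lower the degree, and $x^\vee$ is zero on the other summands of $A^\vee$.
\item The form $\beta$ may be replaced by $\beta(h(\alpha+b\alpha),h(\alpha'+b'\alpha'))$. Here $h\in\on{Sp}(D)$, $b=b_\iota:C\to D$ and $b'=b'_\iota:C'\to D$ are arbitrary and of degree $0$.
\end{itemize}
With such filtrations, $\psi_\tau$ depends only on the restrictions of $\beta$ to the spaces $(C\oplus\Lambda)\times(C'\oplus\Lambda')$. Fix $\iota$ and $\tau$. Call a form of total degree $n+3$ on this space \emph{negligible} if $\lambda_\iota$ kills the corresponding $\psi$ for all $\mathfrak u$, $x$ and $x^\vee$.

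\begin{lemm}\label{negl}
Every form of total degree $n+3$ is negligible.
\end{lemm}

\begin{proof}
The blocks $\Lambda\times\Lambda'$, $\Lambda\times C'$, $C\times\Lambda'$ and $C\times C'$ contribute to $\psi$ terms which are homogeneous in $(x_\iota,x^\vee_\iota)$, of bidegrees $(1,1)$, $(1,0)$, $(0,1)$ and $(0,0)$. So for every translate of $\beta_y$, the first three blocks are negligible. So is the variation of the fourth block when only $b_\iota$ and $b'_\iota$ vary. Let $j$ denote the degree of the first argument, so that $2\leq j\leq n+1$.

The block $\Lambda\times\Lambda'$ has one entry for each $j$ with $3\leq j\leq n$, namely
\[ \pm\langle\theta^3h\ell_j,h\ell'_{n+3-j}\rangle. \]
For general $y$ and $h$ all these entries are nonzero. Indeed $\theta^3\neq0$ on $D_j$. The vectors $\ell_j$ and $\ell'_{n+3-j}$ are independent and their degrees do not add up to $n$, so the pairs $(h\ell_j,h\ell'_{n+3-j})$ are dense in $D_j\times D_{n+3-j}$. The diagonal torus of $\on{GL}(\Lambda)$ scales the entries by distinct characters. Hence every form on $\Lambda\times\Lambda'$ is negligible.

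Next take $b:C_j\to\Lambda_j$ and $b':C'_{n+3-j}\to\Lambda'_{n+3-j}$. The terms linear in $b$, linear in $b'$, and bilinear in $(b,b')$ give all the forms in the other three blocks, for $3\leq j\leq n$.

For $j=n+1$, it follows that the remaining part of the block $C\times\Lambda'$ is negligible. This part is the form $(\alpha,\ell'_2)\mapsto\pm\langle\theta^2\kappa_y\alpha,h\ell'_2\rangle$ on $C_{n+1}\times\Lambda'_2$. A nonzero $\alpha\in C_{n+1}$ is a nonzero differential form with values in $\Fil^n\cL$. So $\theta^2\kappa_y\alpha\neq0$ for general $y$. As $y$ and $h$ vary, our forms therefore span all forms on $C_{n+1}\times\Lambda'_2$. The terms linear in $b':C'_2\to\Lambda'_2$ then give $C_{n+1}\times C'_2$. The case $j=2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
Fix $\iota$ and choose homogeneous bases of the $C_{\iota,\sigma}$ and $C^\vee_{\iota,\sigma}$. The space $T_j$ has a basis indexed by \emph{words} of level $j$. A word is a basis vector of some $C_{j_0,\iota,\sigma_0}$, followed by a nonempty chain of letters going down from $j_0$ to $j$. A letter is either $(\sigma,a\to b)$ with $a>b$, or $(N,a\to a-1)$. The first letter has the form $(\sigma_0,j_0\to b)$.

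The $\tau$-component of $G_j$ has a basis formed by these words and by the basis vectors of $C_{j,\iota,\tau}$. If $\bw$ is one of them and $e$ is a basis vector of $C^\vee_{k,\iota,\tau}$ with $k<j$, let $[\bw,\tau,e]$ be the corresponding basis vector of $\cI_\iota$.

For a word $\bw$ of level $j$ we have $v^0(\bw)=m_\bw\ell_j$. Up to sign, $m_\bw$ is the product of one entry of $x$, for the first letter, and of one entry of $\mathfrak u_\sigma$ for each later letter $(\sigma,a\to b)$. These entries determine the word, since the gaps between them are filled by letters $N$. So the $m_\bw$ are distinct monomials in independent variables.

We show that $\lambda_\iota[\bw,\tau,e]=0$ by induction on $j-k$, using Lemma \ref{negl}. We treat the words. For a basis vector $\bw$ of $C_j$, use in the same way a map $\beta$ supported on $\bw$, and put $m_\bw=1$.

Suppose that $k=j-1$. Let $\beta$ be supported on $\ell_j$ at $\tau$, with $\beta\ell_j=e$. Then $\psi=\sum_\bw m_\bw[\bw,\tau,e]$, and $\lambda_\iota$ kills each coefficient of this polynomial.

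Suppose that $k<j-1$. As $k\geq1$, we have $j\geq3$, so $\Lambda^\vee_{j-1}$ is a line. Let $\ell^\vee$ generate it. Let $\beta$ be supported on $\ell_j$ at $\tau$, with $\beta\ell_j=\ell^\vee$. Let $x^\vee$ be supported on $\ell^\vee$ at $\tau$, with $x^\vee\ell^\vee=e$. Write $\bw^+$ for $\bw$ followed by the letter $(\tau,j\to j-1)$. The $\bw^+$ are the only words of level $j-1$ on which $\mu^1$ is nonzero, and $\mu^1(\bw^+)=m_\bw\ell^\vee$. Thus \eqref{lin} gives
\[ \psi=\textstyle\sum_\bw m_\bw\big([\bw,\tau,e]-[\bw^+,\tau,e]\big). \]
Hence $\lambda_\iota[\bw,\tau,e]=\lambda_\iota[\bw^+,\tau,e]$, which is zero by induction.
\end{proof}

\section{Passage to the limit}

\subsection{The choice of the poles}

\begin{lemm}\label{poles}
There is a good $(y,c)$ at which the map $c\mapsto\sum_i\psi(y_i,\gamma c_i^3)$ vanishes and is a submersion onto $\cI$.
\end{lemm}

\begin{proof}
By Proposition \ref{span}, there are distinct $y_1,\dots,y_a\in\Delta^\flat$ with $\sum_i\psi(y_i,K)=\cI$. The map is a submersion as soon as these points occur among the poles with $c_i\neq0$.

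Choose $y_i^*\neq y_i$ close to $y_i$. By the implicit function theorem there are $\delta_i$ close to $1$ such that
\[ \textstyle\sum_i\psi(y_i,\gamma\delta_i^3)+\sum_i\psi(y_i^*,-\gamma)=0. \]
This equation is homogeneous in the residues. Let $y_0$ be another point of $\Delta^\flat$, and consider
\[ \frac1{w-y_0}+p^k\sum_{i=1}^a\Big(\frac{\delta_i}{w-y_i}-\frac1{w-y_i^*}\Big). \]
As $k\to\infty$, its numerator tends to $\prod(w-y_i)(w-y_i^*)$. Fix $k$ large. The numerator then has $2a$ simple roots, all in $\Delta^\flat\setminus\{y_0\}$.

It remains to cancel the contribution of $y_0$. Let $\zeta$ be a primitive cube root of unity, and replace $1/(w-y_0)$ by
\[ \frac1{1-\zeta}\Big(\frac1{w-y_0}-\frac\zeta{w-y_0^*}\Big). \]
The two new residues add up to $1$, and their cubes add up to $0$. So as $y_0^*\to y_0$, their contribution to $\cI$ tends to $0$. It can be absorbed by a change of the $\delta_i$ which tends to $0$. The new numerator tends to $w-y_0$ times the old one. For $y_0^*$ close to $y_0$, it therefore has $2a+1$ simple roots in $\Delta^\flat$, and the configuration is good.
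\end{proof}

\subsection{Proof of the theorem and of its corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(y,c)$ as in Lemma \ref{poles}. By Proposition \ref{lead}, the function $t^{-1}\Psi(t,c,\nu,0)$ is analytic. As $t\to0$ it converges to the map of Lemma \ref{poles}, as an analytic function of $c$ and uniformly in $\nu\in\Zp$. So for a large integer $\nu$ and $t=p^{3\nu}$, there is a point $c$ at which $\Psi(t,\cdot,\nu,0)$ vanishes and is a submersion.

Fix this $\nu$. By the implicit function theorem, for every small enough $\eta$ there is a point $c(\eta)$ with $\Psi(t,c(\eta),\nu,\eta)=0$. By Proposition \ref{crit}, $S_\eta$ is admissible and geometric. This proves the theorem for $S$, and hence in general.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlim}]
In suitable bases, the $T_i$ are points of a framed crystalline deformation space which converge to the point $T$. By \cite{Ki}, this space carries a family of filtered $\phi$-modules. So there are bases in which $(\phi_i,\Fil_i)\to(\phi,\Fil)$. All the $\phi_i$ lie in the orbit of $\phi$ under $\on{GL}_d(K_0)$. This orbit is locally closed, so the orbit map is open onto it. After changes of basis tending to $1$, we may assume that $\phi_i=\phi$. Theorem \ref{main} then applies.
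\end{proof}

\begin{proof}[Proof of Corollary \ref{corweil}]
By Theorem \ref{main} it is enough to find one geometric filtration. The vector of slopes is a convex combination, with rational coefficients, of permutations of $(h_i)$. After an unramified extension we can assign a permutation to each embedding of $K$, in these proportions. This defines a sum of crystalline characters whose Frobenius eigenvalues are Weil numbers.

We recall why such a character is geometric. Algebraic Hecke characters of CM fields give geometric characters with arbitrary Hodge--Tate weights. Dividing by one of them, we may assume after a finite extension that our character is unramified. Its Frobenius is then a $q$-Weil number $\alpha$, of weight $k$, which is a unit at the chosen prime $\mathfrak p$.

Let $L$ be a Galois CM field containing $\alpha$, whose decomposition group $G_{\mathfrak p}$ has sufficiently divisible order. If complex conjugation fixes $\mathfrak p$, then $\alpha$ is a root of unity and we are done. Otherwise choose an infinity type $(n_\sigma)$ of weight $k$ which vanishes on $G_{\mathfrak p}$, and whose average on each coset $\sigma G_{\mathfrak p}$ is the slope of $\alpha$ at $\sigma\mathfrak p$. A Hecke character of this type is potentially unramified at $\mathfrak p$, and its Frobenius has the same slopes as $\alpha$. By Kronecker's theorem, the two characters agree on an open subgroup.
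\end{proof}

\begin{thebibliography}{BGV}

\bibitem[Be]{Be} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004), 1473--1498.

\bibitem[Be2]{Be2} L. Berger, \emph{An introduction to the theory of $p$-adic representations}, arXiv:math/0210184.

\bibitem[BGV]{BGV} F. Binda, M. Gallauer, A. Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.

\bibitem[BKV]{BKV} F. Binda, H. Kato, A. Vezzani, \emph{On the $p$-adic weight-monodromy conjecture for complete intersections in toric varieties}, arXiv:2207.00369.

\bibitem[CN]{CN} P. Colmez, W. Nizio\l, \emph{On the cohomology of $p$-adic analytic spaces, I: The basic comparison theorem}, arXiv:2104.13448.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem[Fo]{Fo} J.-M. Fontaine, \emph{Deforming semistable Galois representations}, Proc. Natl. Acad. Sci. USA 94 (1997), 11138--11141.

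\bibitem[FM]{FM} J.-M. Fontaine, B. Mazur, \emph{Geometric Galois representations}, in Elliptic curves, modular forms, \& Fermat's last theorem, International Press, 1995.

\bibitem[HK]{HK} D. Helm, E. Katz, \emph{Monodromy filtrations and the topology of tropical varieties}, arXiv:0804.3651.

\bibitem[Il]{Il} L. Illusie, \emph{R\'eduction semi-stable ordinaire, cohomologie \'etale $p$-adique et cohomologie de de Rham, d'apr\`es Bloch--Kato et Hyodo}, Ast\'erisque 223 (1994).

\bibitem[Ki]{Ki} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Kr]{Kr} T. Kreutz, \emph{Hodge structures not coming from geometry}, arXiv:2308.16164.

\bibitem[LV]{LV} B. Lawrence, A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[Li]{Li} T. Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'ENS 40 (2007).

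\bibitem[Mo]{Mo} A. Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. 72 (1993).

\bibitem[Ra]{Ra} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

\bibitem[Sc]{Sc} A. J. Scholl, \emph{Hypersurfaces and the Weil conjectures}, arXiv:0912.2073.

\bibitem[Sh]{Sh} X. Shao, \emph{Hyodo--Kato cohomology in rigid geometry: some foundational results}, preprint, 2025.

\bibitem[Shi]{Shi} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, arXiv:2003.10951.

\bibitem[St]{St} R. Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods 1 (1980).

\bibitem[Ste]{Ste} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[Vo]{Vo} M. Volkov, \emph{A class of $p$-adic Galois representations arising from abelian varieties over $\Qp$}, arXiv:math/0305314.

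\bibitem[Zu]{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
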